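# Steady planar Navier–Stokes flows at rest at infinity with nonzero net force

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

Let $\Omega$ be $\mathbb R^2$ or an exterior plane domain, and write $z=(x,y)$. Consider
$$
-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=a,\qquad \lim_{|z|\to\infty}u=0. \tag{1}
$$
When the net force is nonzero, the linearized problem has no solution. This is the Stokes paradox. Whether the nonlinear problem is solvable is a long-standing question.

**Previous results.** A solution of the equations with $\nabla u\in L^2$ is called a *D-solution*. D-solutions exist in the plane for every compactly supported force [GKR], and in exterior domains with one symmetry axis for arbitrary fluxes [KPR1]. Every D-solution has a limit at infinity [KPR2]. The difficulty is to make that limit zero. This has been done:

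- for data symmetric about **two** orthogonal axes (Galdi [G1], Pileckas–Russo [PR]; see also Yamazaki [Y]);
- near special explicit flows (for example Hillairet–Wittwer [HW]);
- in $\mathbb R^2$, for compactly supported forces of any size with $\int f=0$ (Guillod–Korobkov–Ren [GKR]).

In all these cases the net force, that is, the momentum flux at infinity, vanishes. In [GKR], removing the restrictions on the force and the limit is called the key open problem. For nonzero net force, Guillod and Wittwer [GuW] obtained formal expansions and numerical solutions. To our knowledge, no solution of (1) with nonzero net force has been constructed, even for small symmetric data.

Call a vector field *symmetric* if its first component is even in $y$ and its second is odd. Let $\Omega=\mathbb R^2\setminus\bigcup_jK_j$, where the $K_j$ are finitely many (possibly zero) disjoint closed smooth Jordan domains, each symmetric about the $x$-axis.

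**Theorem.** *For all symmetric $f\in C_c^\infty(\mathbb R^2)$ and $a\in C^\infty(\partial\Omega)$, problem (1) has a smooth symmetric solution with $\nabla u\in L^2(\Omega)$ and $u\to0$ uniformly at infinity.*

There is no condition on the size of the data, the fluxes, or the net force. For example, (1) is solvable in $\mathbb R^2$ for every smooth compactly supported force $g(|z|)F$ with $F\in\mathbb R^2$. The theorem settles existence for (1) under one reflection symmetry. It does not cover nonsymmetric data or nonzero limits, and it gives no decay rate.

**Method.** Chan, Chen and Czubak [CCC] showed that on the hyperbolic plane the curvature supplies a coercive zeroth-order term. The velocity is then in $L^2$ and tends to zero, and barriers give exponential decay of the vorticity. We insert such a term, with coefficient $\varepsilon$, into the Euclidean equations. We then prove that the condition at infinity survives as $\varepsilon\to0$.

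If the condition were lost, a barrier uniform in $\varepsilon$ would produce, at a large scale, a nonconstant Euler flow with one-signed vorticity in a half-plane. A monotonicity formula forces that flow to reverse direction at infinity. An energy identity excludes the reversal. Euler blow-downs were used earlier in this subject in [KR, GKR].

## 2. Notation and quoted results

Let $(r,\theta)$ be polar coordinates, and put
$$
H=\{y>0\},\quad \mathcal A_\rho=\{\rho<r<2\rho\},\quad d=(x^2+y^4)^{1/4},\quad \sigma=r-x.
$$
Then $y^2\le2r\sigma$ and $d^2\le r(1+2\sigma)$. If $d\ge2$, then $d/2\le r\le2d^2$. The set $\{d<\lambda\}$ has area $C\lambda^3$.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Set $\chi_\rho=\chi(r/\rho)$.

Choose $r_0\ge1$ so that $B_{r_0/2}$ contains the obstacles and $\operatorname{supp}f$. Put $E=\{r\ge r_0\}$ and $E^+=E\cap\overline H$. Let $Q_j$ be the flux of $a$ out of $K_j$, and $Q=\sum Q_j$. Let $S$ be a smooth symmetric field equal to $Qz/(2\pi r^2)$ for $r\ge r_0/2$, with $S=0$ if $Q=0$.

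For a symmetric solenoidal $u$, the vorticity $\omega=\partial_xu_2-\partial_yu_1$ is odd in $y$. The mean of $u$ on the circle of radius $r$ is $\bar u(r)e_1$, and
$$
\bar u'(r)=-\frac1\pi\int_0^\pi\omega\sin\theta\,d\theta. \tag{2}
$$
If $u$ has flux $Q$, write $u=\nabla^\perp\psi=(\psi_y,-\psi_x)$ in $E^+$, with $\psi=0$ on the positive axis and $\psi=Q/2$ on the negative axis. Thus $\omega=-\Delta\psi$. Suppose $|u-Ue_1|\le\tau$ on an upper semicircle. Integrating from the nearer endpoint gives, on that semicircle,
$$
|\psi-Uy|\le2\tau y+|Q|\mathbf 1_{x<0}. \tag{3}
$$

Besides standard elliptic and Stokes theory, we use two facts about an arbitrary D-solution of the unforced equations outside a disc.

**(F1)** $u$ converges uniformly to a constant vector at infinity [KPR2], and $\omega=O(r^{-3/4}\log r)$ [GW].

**(F2)** If the limit is $e_1$, then $u_1-1=O(r^{-1/2})$ and $u_2=O(r^{-1}\log^2r)$ (Sazonov [Sa], Smith [Sm]; see [G2, §§XII.7–XII.8]).

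## 3. The damped problem

For small $\varepsilon>0$, consider
$$
-\Delta u+u\cdot\nabla u+\varepsilon(u-S)+\nabla p=f,\quad \operatorname{div}u=0,\quad u|_{\partial\Omega}=a,\quad u-S\in H^1(\Omega). \tag{4}
$$

**Lemma 1.** *Problem (4) has a smooth symmetric solution. If there is an obstacle, then*
$$
\|\nabla u\|_2^2+\varepsilon\|u-S\|_2^2\le C \tag{5}
$$
*uniformly in $\varepsilon$. If $\Omega=\mathbb R^2$, the left side is at most $\int f\cdot u$.*

*Proof.* In the plane, apply Galerkin's method with symmetric solenoidal test fields. The equation holds against fields of the opposite parity automatically.

With obstacles we first extend $a$, using a version of Fujita's virtual drain [F]. Let $g(x)=(1+x^2)^{1/4}$. For small $\delta$, choose a smooth odd $\beta$ with $\beta(s)=1/2$ for $s\ge\delta$ and $|s\beta'(s)|\le\delta$. Choose $(x_j,0)\in\operatorname{int}K_j$ and set
$$
B=\sum_jQ_j\mathbf 1_{x>x_j}\nabla^\perp\big[\beta(y/g(x))\big].
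$$
This field is smooth and solenoidal on $\overline\Omega$ and has the same fluxes as $a$. It is supported in $\{|y|\le g(x)\}$, with $|B_1|\le C\delta/|y|$ and $|B_2|\le C\delta/(1+|x|)$.

Hopf's construction, followed by symmetrization, extends $a-B$ to a solenoidal field $A_0$ of bounded support with $\||A_0||w|\|_2\le\delta\|\nabla w\|_2$ for $w\in H^1_0(\Omega)$. In $E$ we have $B-S=\nabla^\perp\gamma$, with $\gamma$ odd and bounded. Put
$$
A=A_0+B-\nabla^\perp(\chi_{1/\varepsilon}\gamma)=A_0+(1-\chi_{1/\varepsilon})B+A'.
$$
Then $|A'|\le C\varepsilon$, and $A=S$ for $r\ge2/\varepsilon$. For large $x$, $|B|^2+|\nabla B|\le C_\delta/x$ on a strip of width $O(\sqrt x)$. Hence
$$
\|\nabla A\|_2+\|A\|_4+\sqrt\varepsilon\|A-S\|_2\le C_\delta .
$$

Let $w\in C_c^\infty(\Omega)$ be symmetric and solenoidal. Hardy's inequality gives $\|w_2/y\|_2\le2\|\nabla w\|_2$. Since $w$ vanishes on an obstacle, $\|w\|_{L^4(\mathcal A_\rho)}^2\le C\rho\log\rho\,\|\nabla w\|_2^2$ for $\rho\ge2$. Hölder's inequality and dyadic summation give
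$$
\int_{|y|\le g(x)}\frac{|w|^2}{1+x^2}\le C\|\nabla w\|_2^2 .
$$
Consequently
$$
\Big|\int(w\cdot\nabla w)\cdot A\Big|=\Big|\int\operatorname{curl}w\,(w_1A_2-w_2A_1)\Big|\le(C\delta+C_\delta\sqrt\varepsilon)\big(\|\nabla w\|_2^2+\varepsilon\|w\|_2^2\big).
$$
The Galerkin approximations $u=A+w$ satisfy
$$
\|\nabla w\|_2^2+\varepsilon\|w\|_2^2=\int(w\cdot\nabla w)\cdot A+\int\big(f-\varepsilon(A-S)\big)\cdot w+\int(A\otimes A-\nabla A):\nabla w .
$$
Fixing $\delta$ small and taking $\varepsilon$ small gives existence and (5). ∎

Write $L=-\Delta+u\cdot\nabla$. In $E$,
$$
L\omega+\varepsilon\omega=0. \tag{6}
$$
The argument of [CCC] now applies. Since $u-S\in H^1$ and $u\cdot\nabla u\in L^{4/3}$, local Stokes estimates give $u\to0$ uniformly. Local estimates for (6) give $\omega\to0$. For small $\kappa>0$, $e^{-\kappa r}$ is a supersolution of (6). Thus $\omega$ and $\nabla\omega$ decay exponentially, at a rate depending on $\varepsilon$. This justifies the integrations by parts below.

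The next lemma is a damped, symmetric counterpart of the basic velocity estimates of [GKR, KZ].

**Lemma 2.** *For $\rho\ge r_0$, with $N=1+\|\nabla u\|_2$ and $C$ absolute,*
$$
|\bar u(\rho)|\le CN,\qquad \Big|\int_H\chi_\rho\,\omega\,u\cdot\nabla\theta\Big|\le CN\|\omega\|_{L^2(\mathcal A_\rho)}, \tag{7}
$$
$$
\int\chi_\rho'\,\bar u^2\,dr\le CN\|\omega\|_{L^2(r>\rho)}. \tag{8}
$$

*Proof.* Test (6) on $E$ with $\chi_\rho\omega/\sqrt{\omega^2+\delta^2}$ and let $\delta\to0$. Keeping the contribution of the axis gives Kato's inequality in the form
$$
\int_{y=0}\chi_\rho|\omega_y|\,dx+\varepsilon\int_H\chi_\rho|\omega|\le\int_H|\omega|(\Delta\chi_\rho+u\cdot\nabla\chi_\rho).
$$
Next test (6) on $H$ with $\theta\chi_\rho$. Since $\Delta(\theta\chi_\rho)=\theta\Delta\chi_\rho$,
$$
I:=\int_H\chi_\rho\omega\,u\cdot\nabla\theta=\int_{y=0}\theta\chi_\rho\omega_y\,dx+\varepsilon\int_H\theta\chi_\rho\omega-\int_H\theta\omega(\Delta\chi_\rho+u\cdot\nabla\chi_\rho).
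$$
Let $X^2$ be the left side of (8). Poincaré's inequality gives $|\bar u(\rho)|+\rho^{-1}\|u\|_{L^2(\mathcal A_\rho)}\le C(X+N)$. Therefore
$$
|I|\le C(X+N)\|\omega\|_{L^2(\mathcal A_\rho)} .
$$
By (2) and $\bar u(\infty)=0$, the part $\bar ue_1$ of $u$ contributes $\pi\int\chi_\rho\bar u\bar u'\,dr=-\frac\pi2X^2$ to $I$. By Wirtinger's inequality, the remainder contributes at most $N\|\omega\|_{L^2(r>\rho)}$ in absolute value.

Thus $X^2\le C(X+N)\|\omega\|_{L^2(r>\rho)}$. This gives $X\le CN$, and all three claims follow. ∎

When $\Omega=\mathbb R^2$, (7) gives $\int f\cdot u\le C_fN$. So (5) holds in that case too.

Take $\varepsilon_k\to0$. A subsequence of the solutions $u_k$ converges, smoothly on compact subsets of $\Omega$ and weakly in $H^1$ on bounded subsets, to a symmetric D-solution with data $f,a$. From now on, $u,\omega,\psi$ refer to this limit. By (F1) and symmetry, $u\to\lambda e_1$ at infinity.

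**We assume $\lambda\ne0$ and derive a contradiction.** Reflection in the $y$-axis and the Navier–Stokes scaling preserve the form of (4). Enlarging $r_0$ if necessary, we may assume $\lambda=1$.

## 4. The far field of the limit

Define
$$
G=\frac{y\,e^{-\sigma/2}}{\sqrt{4\pi}\,r^{3/2}},\qquad D(t,s)=\frac{s\,e^{-s^2/4t}}{\sqrt{4\pi}\,t^{3/2}}\mathbf 1_{t>0}.
$$
For positive $t$ and $s$ respectively, $\int_0^\infty sD\,ds=1$ and $\int_0^\infty D\,dt=1$.

The following is a weak form of the expansion of Babenko [B] and Clark [C]. We include a proof, valid for any flux.

**Lemma 3.** *There are $m\in\mathbb R$ and $\mu\in(0,1/4)$ with $\omega=mG+O(r^{-17/16}e^{-\mu\sigma})$ in $E$.*

*Proof.* By (F2), $Le^{-\sigma/4}\ge r^{-1}e^{-\sigma/4}(\sigma/8-C\sqrt\sigma)$, which is positive for large $\sigma$. The maximum principle gives $|\omega|\le Ce^{-\sigma/4}$. Interpolation with (F1) gives $|\omega|\le Cr^{-2/3}e^{-c\sigma}$.

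Let $\tilde\omega=\chi_{r_0}\omega$ and $F=(u-e_1)\tilde\omega$. By (F2),
$$
|F_1|\le C(1+d)^{-9/4},\qquad |F_2|\le C(1+d)^{-13/4}.
$$
We have $(-\Delta+\partial_x)\tilde\omega=g-\operatorname{div}F$, with $g$ odd and compactly supported. The fundamental solution $\Gamma=(2\pi)^{-1}e^{x/2}K_0(r/2)$ has locally integrable gradient, and $|\partial_x^i\partial_y^j\Gamma|\le Cd^{-1-2i-j}$ for $r\ge1$. Uniqueness of decaying solutions gives
$$
\tilde\omega=\Gamma*g-\Gamma_x*F_1-\Gamma_y*F_2 .
$$
Split each integral into the regions $d(z')\le d(z)/10$, $d(z-z')\le d(z)/10$, and the rest. Using $\int g=0$, we obtain
$$
\Gamma*g=-\Big(\int yg\Big)\Gamma_y+O(d^{-3}),\qquad \Gamma_x*F_1=O(d^{-9/4}\log d),
$$
$$
\Gamma_y*F_2=\Big(\int F_2\Big)\Gamma_y+O(d^{-9/4}).
$$
Since $\Gamma_y=-\frac12G\,(1+O(1/r))$, we get $\omega-mG=O(r^{-9/8}\log r)$. Interpolate this with $\omega-mG=O(e^{-\sigma/4})$. ∎

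For large $c$, put $h_c(s)=\int_0^s\chi(t/c)\,dt$, a convex function. Define
$$
\mathcal E_k(\rho)=\int_H\chi_\rho\big(\omega_k^2+\varepsilon_k|u_k-S|^2\big),\qquad J(c)=\int_{E^+}h_c''(\psi)|u|^2\omega .
$$

**Lemma 4.** *We have $\lim_{\rho\to\infty}\limsup_k|\mathcal E_k(\rho)-m|=0$ and $\lim_{c\to\infty}J(c)=m$. In particular $m\ge0$.*

*Proof.* Let $\varphi_k=\psi_k-Q\theta/2\pi$. It vanishes on the axis, and $\nabla^\perp\varphi_k=u_k-S\in L^2$. Testing (6) with $\chi_\rho\varphi_k$ gives
$$
\begin{aligned}
\mathcal E_k(\rho)={}&\int_H\omega_k\big(\varphi_ku_k\cdot\nabla\chi_\rho+2\nabla\varphi_k\cdot\nabla\chi_\rho+\varphi_k\Delta\chi_\rho\big)\\
&-\frac Q{2\pi}\int_H\chi_\rho\omega_ku_k\cdot\nabla\theta-\varepsilon_k\int_H\varphi_k\nabla\varphi_k\cdot\nabla\chi_\rho .
\end{aligned}
$$
Let $k\to\infty$ and then $\rho\to\infty$. The second line tends to zero, by (7) and local convergence. The last two terms of the first line are $O(\rho^{-1}\int_{\mathcal A_\rho}|\omega|)=O(\rho^{-1/2})$.

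Under the substitution $(x,y)=(\nu^2X,\nu Y)$ with $\nu\to\infty$, Lemma 3 and (3) give, almost everywhere,
$$
\nu^2\omega\to mD(X,Y),\qquad \psi/\nu\to Y,\qquad u\to e_1 .
$$
With $\nu^2=\rho$, the remaining term tends to $m\iint\chi'(X)\,YD=m$. Its integrand is dominated by $C(1+Y)e^{-\mu Y^2/4}\mathbf 1_{|X|\le2}$.

With $\nu=c$, we obtain $J(c)\to m\iint\chi'(Y)D=m$. Here the integrand is supported in $1/2\le Y\le3$ and dominated by $C(1+|X|)^{-17/16}$. ∎

Since $mG\ge0$ in $H$, Lemma 3 now yields, with $\omega_-=\max(-\omega,0)$,
$$
\alpha_0:=1+\sup_Ed^2|\omega|<\infty,\qquad d^2\omega_-\to0\quad\text{as }d\to\infty\text{ in }H. \tag{9}
$$

## 5. A barrier uniform in the damping

In this section we drop the index $k$ from a solution of (4). For $\ell\ge100(r_0+|Q|)$ and $T\ge(100\ell)^2$, put
$$
\mathcal N=\overline H\cap\{\ell\le d\le\sqrt T\},\qquad e(d)=(\ell/d)^{1/8}+(d/\sqrt T)^{1/8}.
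$$

**Lemma 5.** *There are absolute constants $\delta_0,C_0>0$ with the following property. Suppose $|U-1|\le\delta_0$ and*
$$
\begin{aligned}
|u-Ue_1|&\le\delta_0\big[(\ell/r)^{1/8}+(r/T)^{1/16}\big]&&\text{for }\ell/2\le r\le2T,\\
d|\omega|+1/d&\le\delta_0\,e(d)&&\text{in }\mathcal N .
\end{aligned} \tag{10}
$$
*Let $\zeta$ be $\omega$ or $-\omega$. If $\alpha>0$ and $\zeta\le\alpha\ell^{-2}$ on $H\cap\{d=\ell\}$, then*
$$
\zeta\le C_0\alpha\,d^{-2}\big(|\psi|/d+e(d)\big)\ \text{ in }\mathcal N,\qquad \zeta\le C_0\alpha\,(d^{-2}+T^{-1})\ \text{ in }H\cap\{d\ge\ell\}. \tag{11}
$$

*Proof.* **Step 1: heat barriers.** Let $\mathcal H=\partial_t-\partial_s^2$, $\hat d=(t^2+s^4)^{1/4}$, and $\Sigma=(\{t\le0\}\cup\{s\ge0\})\setminus\{0\}$. Homogeneity refers to the dilations $(t,s)\mapsto(\nu^2t,\nu s)$. Away from the origin, $D$ is smooth, has degree $-2$, and satisfies $\mathcal HD=0$. On $\Sigma$ it is positive when $t,s>0$ and zero otherwise.

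Choose a smooth positive $q$ of degree $2$, equal to $s^2-10t$ near $\{t\le0\}$ and to $s^2+t$ near $\{s=0,\ t>0\}$. For $0<\gamma<2$,
$$
\mathcal H(q^{-\gamma})=\gamma q^{-\gamma-2}\big[q(q_{ss}-q_t)-(\gamma+1)q_s^2\big]>0\quad\text{on }\Sigma\cap\{D=0\}.
$$
Also $\mathcal H(\pm t^{\pm1/16}D)=\frac1{16}t^{-1\pm1/16}D$. The set $\Sigma\cap\{\hat d=1\}$ is compact. Hence, for $C_1$ large and then $C_2$ large, the functions
$$
P_\pm=q^{-1\pm1/16}\pm C_1t^{\pm1/16}D
$$
satisfy on $\Sigma$
$$
\mathcal HP_\pm\ge c\,\hat d^{-4\pm1/8},\qquad P_+\ge c\,\hat d^{-2+1/8},\qquad P_-+C_2\hat d^{-1/8}D\ge c\,\hat d^{-2-1/8}.
$$

**Step 2: stream-function coordinates.** For small $\delta_0$, (10) and (3) give
$$
|\psi-y|\le y/10+|Q|\mathbf 1_{x<0}\quad\text{in }\mathcal N. \tag{12}
$$
Thus $(t,s)=(Ux,\psi)$ lies in $\Sigma$, and $d/2\le\hat d\le2d$. For a function $F$ evaluated at $(Ux,\psi)$,
$$
LF=Uu_1F_t-|u|^2F_{ss}-U^2F_{tt}+2Uu_2F_{ts}+\omega F_s .
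$$
If $F$ has degree $n$, then by (10) this equals $U^2\mathcal HF+O(\delta_0e(d)d^{n-2})$. Set
$$
Z=2C_2D+\ell^{1/8}P_-+T^{-1/16}P_+ .
$$
For small $\delta_0$ we obtain in $\mathcal N$, with absolute constants,
$$
LZ\ge c_1e(d)d^{-4},\qquad c_1e(d)d^{-2}\le Z\le Cd^{-2}\big(|\psi|/d+e(d)\big). \tag{13}
$$

**Step 3: vorticity returning from outside.** Put
$$
\xi=\tfrac12\Big[\big(1-4\psi/\sqrt T\big)_+^2-2x^2/T^2\Big]_+ .
$$
By (12), $0\le\xi\le1$ in $\mathcal N$, and $\xi=0$ on $\{d=\sqrt T\}$. Also $\xi\ge1/3$ on the curve $\mathcal C=\overline H\cap\{d=\sqrt T/100\}$. Where $\xi>0$,
$$
2L\xi\le-\frac{32|u|^2}T+\frac{4|u|}T+\frac4{T^2}+\frac{C|\omega|}{\sqrt T}\le\frac{C|\omega|}{\sqrt T}.
$$
Hence $T^{-1}L\xi\le C\delta_0e(d)d^{-4}$ there.

Fix an absolute $C_3$ with $Z\le C_3/(6T)$ on $\mathcal C$, and let
$$
V=Z+C_3(1-\xi)/T .
$$
After decreasing $\delta_0$, we have $LV>0$ where $\xi>0$. On $\mathcal C$ we have $V\le5C_3/(6T)$.

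Let $M$ be the supremum of $\zeta_+$ on $H\cap\{d\ge\sqrt T/100\}$. The function $\zeta$ solves (6) and vanishes on the axis and at infinity, so $M=\max_{\mathcal C}\zeta_+$. Put $\kappa=\max(\alpha/c_1,\,MT/C_3)$. Then $\zeta\le\kappa V$ on $\partial\mathcal N$.

Suppose $\zeta-\kappa V$ has a positive interior maximum. At that point $L\zeta=-\varepsilon\zeta<0$. If $\xi>0$ there, this contradicts $LV>0$. If $\xi=0$ there, the smooth function $\zeta-\kappa(Z+C_3/T)$ has a maximum at the same point, which contradicts $LZ>0$.

Thus $\zeta\le\kappa V$ in $\mathcal N$. On $\mathcal C$ this gives $MT/C_3\le5\kappa/6$, so $\kappa=\alpha/c_1$. Now (11) follows from (13), the bound on $M$, and the inequality $T^{-1}\le e(d)d^{-2}$ in $\mathcal N$. ∎

## 6. The Euler limit

Set $\Lambda=(C_0+1)\alpha_0$. Let $R_k\in[0,\infty]$ be the supremum of those $R$ for which
$$
|\omega_k|\le\Lambda(d^{-2}+R^{-1})\quad\text{in }E. \tag{14}
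$$
Fix a large $\ell$. For large $k$, local convergence gives $|\omega_k|\le\alpha_0d^{-2}$ in $E\cap\{d\le\ell\}$. The maximum principle then gives $|\omega_k|\le\alpha_0\ell^{-2}$ for $d\ge\ell$. Hence $R_k\to\infty$.

**Lemma 6.** *Suppose (14) holds with finite $R=R(k)\to\infty$. Then there are symmetric solenoidal fields $W_k$ on $\mathbb R^2$, bounded in $C^{1/2}$ on every ball, such that*
$$
\|\nabla W_k\|_2\le C,\qquad|\operatorname{curl}W_k|\le\Lambda,\qquad W_k(0)=U_ke_1\to e_1,
$$
$$
|u_k(z)-W_k(z/R)|\le Cr^{-1/8}\quad\text{for }r\ge2r_0. \tag{15}
$$

*Proof.* Let $\tilde u=\chi_{r_0}u_k$, and let $g$ be $\operatorname{curl}\tilde u$ truncated at the levels $\pm\Lambda/R$. Both $\operatorname{curl}\tilde u-g$ and $\operatorname{div}\tilde u$ are bounded by $C(1+d)^{-2}\in L^2$. Let $w$ be the Biot–Savart field with this curl and this divergence. It is symmetric, $\|\nabla w\|_2\le C$, and
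$$
|w(z)|\le C\int\frac{(1+d(z'))^{-2}}{|z-z'|}\,dz' .
$$
The region $|z'|\le r/2$ contributes $O(r^{-1/2})$. Elsewhere $(1+d(z'))^{-2}\le Cr^{-1/8}(1+d(z'))^{-7/4}$. The function $(1+d)^{-7/4}$ lies in $L^{15/8}\cap L^\infty$, so its convolution with $1/|z|$ is bounded. Thus $|w|\le Cr^{-1/8}$.

Put $W_k(z)=(\tilde u-w)(Rz)$. This gives (15) and the bounds on the gradient and the curl. Interior div–curl estimates bound $\nabla W_k$ in $L^4_{\rm loc}$, and hence bound the local $C^{1/2}$ seminorms. By symmetry, $W_k(0)=U_ke_1$. Letting $k\to\infty$ and then $r\to\infty$ in (15) gives $U_k\to1$. ∎

It follows that
$$
\limsup_k\varepsilon_kR_k^2<\infty. \tag{16}
$$
Otherwise we could apply Lemma 6 along a subsequence with $R\le R_k$ and $\varepsilon_kR^2\to\infty$. For a small fixed $\tau$ we would have $|u_k-S|\ge1/2$ on $\mathcal A_{\tau R}$, contradicting (5).

Apply Lemma 6 with $R=R_k$. Along a subsequence, $W_k\to v$ locally uniformly. Then $u_k(R_k\cdot)\to v$ locally uniformly away from $0$. Moreover $\varpi_k:=R_k\omega_k(R_k\cdot)$ converges to $\varpi:=\operatorname{curl}v$ weakly in $L^2_{\rm loc}(H)$. Equation (6) becomes
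$$
\operatorname{div}\big(\varpi_k\,u_k(R_k\cdot)\big)=R_k^{-1}\Delta\varpi_k-\varepsilon_kR_k\varpi_k .
$$
By (16) and (7), the continuous symmetric solenoidal field $v$ satisfies $v(0)=e_1$ and
$$
\nabla v\in L^2,\qquad\varpi\in L^\infty,\qquad\sup_r|\bar v(r)|<\infty,\qquad\operatorname{div}(\varpi v)=0\ \text{ in }H. \tag{17}
$$

**Lemma 7.** *The field $v$ is not constant, and $\varpi\ge0$ in $H$. There is also a fixed $\tau\in(0,1)$ with the following property. For each $\eta>0$, all large $\ell$ and all $k\ge k(\eta,\ell)$, estimates (11) and (12) hold for $u_k$ with $\zeta=-\omega_k$, $\alpha=\eta$ and $T=\tau R_k$.*

*Proof.* By (14) and Lemma 6, for $2r_0\le r\le4R_k$,
$$
|u_k-U_ke_1|\le Cr^{-1/8}+C(r/R_k)^{1/2},\qquad d|\omega_k|+\frac1d\le\frac{\Lambda+1}d+\frac{\Lambda d}{R_k}.
$$
So (10) holds with $T=\tau R_k$ for one small $\tau$, every large $\ell$, and large $k$. By (9) and local convergence, $-\omega_k\le\eta\ell^{-2}$ on $H\cap\{d=\ell\}$ once $\ell$ and then $k$ are large. Lemma 5 gives the last assertion.

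On a compact subset of $H$ dilated by $R_k$, we have $d\ge y\ge cR_k$. Thus (11) gives $\varpi\ge-C_0\eta/\tau$ for every $\eta>0$. Hence $\varpi\ge0$.

Suppose $v$ is constant. Then on $B_4$,
$$
|W_k-W_k(0)|\le\min\big(C|z|^{1/2},o(1)\big)\le o(1)\,|z|^{1/4}.
$$
So (10) holds even with $T=2R_k$, for a fixed large $\ell$ and large $k$. Apply Lemma 5 to both signs with $\alpha=\alpha_0$, and use local convergence on $\{d\le\ell\}$. This proves (14) with $R=2R_k$, contradicting the definition of $R_k$. ∎

By (2), $\bar v$ is nonincreasing. Since it is bounded, it has a finite limit $v_\infty$, and
$$
\int_H\frac{y\,\varpi}{r^2}<\infty. \tag{18}
$$
Since $\nabla v\in L^2$, there are radii $b_j\to\infty$ with $\int|\partial_\theta v(b_j,\theta)|^2d\theta\to0$. Therefore
$$
\sup_{r=b_j}|v-v_\infty e_1|\to0. \tag{19}
$$

## 7. A monotonicity formula

**Lemma 8.** $v_\infty<0$.

*Proof.* With $t=\log(r/r')$, the Green function of $H$ is
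$$
\mathcal G(z,z')=\frac1{4\pi}\log\frac{\cosh t-\cos(\theta+\theta')}{\cosh t-\cos(\theta-\theta')}.
$$
Let $\Psi$ be the stream function of $v$ that vanishes on the axis. Let $\Psi_1=\int_H\mathcal G(\cdot,z')\varpi(z')\,dz'\ge0$, which converges by (17) and (18). Dominated convergence gives
$$
\int_0^\pi\Psi_1\sin\theta\,d\theta=\frac12\int_H\min\Big(\frac r{r'},\frac{r'}r\Big)\sin\theta'\,\varpi(z')\,dz'=o(r).
$$
Since $|\sin n\theta|\le n\sin\theta$, every sine coefficient of $\Psi_1$ is $o(r)$. The function $\Psi-\Psi_1-v_\infty y$ extends to an odd entire harmonic function. By (19), all its coefficients vanish. Hence $\Psi=v_\infty y+\Psi_1$.

Using $v\cdot\nabla\theta=-\Psi_r/r$, we get
$$
\int_H\varpi\,v\cdot\nabla\theta=-v_\infty\int_H\frac{y\varpi}{r^2}+\frac1{4\pi}\iint e^{-t}\sinh t\;\Pi\;\frac{\varpi(z)\varpi(z')}{rr'}\,dz\,dz',
$$
where
$$
\Pi=\frac1{\cosh t-\cos(\theta-\theta')}-\frac1{\cosh t-\cos(\theta+\theta')}>0 .
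$$
The double integral converges absolutely. For $|t|\ge1$, we have $e^{-t}|\sinh t|\,\Pi\le C\sin\theta\sin\theta'$, and (18) applies. For $|t|\le1$, the same kernel is at most $C/(|t|+|\theta-\theta'|)$. Young's inequality then applies in the variables $(\log r,\theta)$, in which $r\varpi\in L^2$.

Symmetrizing in $z,z'$ yields
$$
\int_H\varpi\,v\cdot\nabla\theta=-v_\infty\int_H\frac{y\varpi}{r^2}-\frac1{4\pi}\iint\sinh^2t\;\Pi\;\frac{\varpi(z)\varpi(z')}{rr'}\,dz\,dz'. \tag{20}
$$

The left side is zero. To see this, test $\operatorname{div}(\varpi v)=0$ with $\theta\,\chi_s(1-\chi_b)\,\chi(y/\delta)$. The error from the last factor vanishes as $\delta\to0$, because $\varpi$ is bounded and $v_2$ is continuous and zero on the axis. The radial errors are $O(s)$ and $O(\|\varpi\|_{L^2(\mathcal A_b)})$ by (17). They vanish as $s\to0$ and $b\to\infty$.

If $v_\infty\ge0$, then (20) forces $\varpi=0$. Then $\nabla v$ is harmonic and in $L^2$, so $v$ is constant. This contradicts Lemma 7. ∎

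## 8. End of the proof

The reversed flow encloses the streamlines that leave the origin. We show that the enclosed region dissipates all the escaping energy $m$.

By (19), fix $b>2$ such that $|v-v_\infty e_1|\le|v_\infty|/4$ on $\{r=b\}$ and
$$
\bar v(r)\le v_\infty/2<0\quad\text{for }r\ge b. \tag{21}
$$
For large $k$, (3) with $U=v_\infty$ gives $\psi_k\le|Q|$ on the upper semicircle of radius $bR_k$. Put
$$
\mathcal D_k=H\cap\{r_0<r<bR_k\}.
$$
Fix $\rho\ge r_0$, and then a large $c>1+|Q|+\sup_{E^+\cap B_{2\rho}}|\psi|$. For large $k$, $h_c(\psi_k)$ vanishes near $\partial\mathcal D_k$, and $0\le h_c'(\psi_k)\le\chi_\rho$.

Test (6) on $\mathcal D_k$ with $h_c(\psi_k)$. The convection term vanishes, as in the Prandtl–Batchelor argument, and we obtain
$$
I_k:=\int_{\mathcal D_k}h_c'(\psi_k)\big(\omega_k^2+\varepsilon_k|u_k|^2\big)=\int_{\mathcal D_k}h_c''(\psi_k)|u_k|^2\omega_k . \tag{22}
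$$
Integrating $\Delta(h_c(\psi_k))$ and using (5) also gives
$$
\int_{\mathcal D_k}h_c''(\psi_k)|u_k|^2=\int_{\mathcal D_k}h_c'(\psi_k)\,\omega_k\le CR_k. \tag{23}
$$

We claim that
$$
\liminf_kI_k\ge J(c). \tag{24}
$$
Given $\eta>0$, take $\ell\ge8c$ large and $T=\tau R_k$ as in Lemma 7. Split the right side of (22) into three parts. The constants below do not depend on $\eta$, $\ell$ or $k$.

1. On $\{d\le\ell\}$, the integral converges to the corresponding part of $J(c)$.

2. On $\mathcal N$, the integrand is supported where $c\le\psi_k\le2c$. By (12), $y\le4c$ there, so $d^2$ is comparable to $|x|$. Also $h_c''(\psi_k)|u_k|^2\le C/c$. By (11), the negative part contributes at most
$$
C\eta\int_{\ell^2/2}^T\Big(\frac c{\sqrt x}+\Big(\frac{\ell^2}x\Big)^{1/16}+\Big(\frac xT\Big)^{1/16}\Big)\frac{dx}x\le C\eta .
$$

3. On $\{d\ge\sqrt T\}$, (11) gives $(\omega_k)_-\le C\eta/R_k$. By (23), the negative part contributes at most $C\eta$.

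Letting $k\to\infty$, then $\ell\to\infty$, then $\eta\to0$ proves (24).

By (16), $\varepsilon_k\|S\|_{L^2(\mathcal D_k)}^2\le C\varepsilon_k\log R_k\to0$. In view of (5), we may therefore replace $|u_k|^2$ by $|u_k-S|^2$ in the definition of $I_k$, with error $o(1)$. Since $h_c'(\psi_k)\le\chi_\rho$,
$$
I_k+\int_{H\cap\{r>bR_k\}}\omega_k^2\le\mathcal E_k(\rho)+o(1).
$$
Together with (24), this gives
$$
\limsup_k\int_{H\cap\{r>bR_k\}}\omega_k^2\le\limsup_k\mathcal E_k(\rho)-J(c).
$$
Let $c\to\infty$ and then $\rho\to\infty$. By Lemma 4, the right side tends to $m-m=0$. Hence $\|\omega_k\|_{L^2(r>bR_k)}\to0$.

Finally, apply (8) to $u_k$ at radius $bR_k$ and pass to the limit. We obtain
$$
\int\chi_b'\,\bar v^2\,dr=0,
$$
which contradicts (21). Therefore $\lambda=0$, and $u$ solves (1). ∎

## References

[B] K. I. Babenko, The asymptotic behavior of a vortex far away from a body in a plane flow of viscous fluid, *J. Appl. Math. Mech.* 34 (1970).

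[C] D. C. Clark, The vorticity at infinity for solutions of the stationary Navier–Stokes equations in exterior domains, *Indiana Univ. Math. J.* 20 (1971).

[CCC] C. H. Chan, C.-K. Chen, M. Czubak, Asymptotic behavior of the steady Navier–Stokes equation on the hyperbolic plane, arXiv:1705.08880.

[F] H. Fujita, On stationary solutions to Navier–Stokes equation in symmetric plane domains under general outflow condition, *Pitman Res. Notes Math.* 388 (1998).

[G1] G. P. Galdi, Stationary Navier–Stokes problem in a two-dimensional exterior domain, in *Handbook of Differential Equations: Stationary PDE*, vol. I (2004).

[G2] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[GKR] J. Guillod, M. Korobkov, X. Ren, Existence and uniqueness for plane stationary Navier–Stokes flows with compactly supported force, *Comm. Math. Phys.* 397 (2023); arXiv:2111.11042.

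[GuW] J. Guillod, P. Wittwer, Asymptotic behaviour of solutions to the stationary Navier–Stokes equations in two dimensional exterior domains with zero velocity at infinity, arXiv:1307.6807.

[GW] D. Gilbarg, H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier–Stokes equations with bounded Dirichlet integral, *Ann. Scuola Norm. Sup. Pisa* 5 (1978).

[HW] M. Hillairet, P. Wittwer, On the existence of solutions to the planar exterior Navier Stokes system, arXiv:1207.3779.

[KPR1] M. Korobkov, K. Pileckas, R. Russo, The existence of a solution with finite Dirichlet integral for the steady Navier–Stokes equations in a plane exterior symmetric domain, *J. Math. Pures Appl.* 101 (2014).

[KPR2] M. Korobkov, K. Pileckas, R. Russo, On convergence of arbitrary D-solution of steady Navier–Stokes system in 2D exterior domains, *Arch. Ration. Mech. Anal.* 233 (2019).

[KR] M. Korobkov, X. Ren, Leray's plane stationary solutions at small Reynolds numbers, arXiv:2105.08898.

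[KZ] M. Korobkov, Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier–Stokes equations through vorticity, arXiv:2609.30844.

[PR] K. Pileckas, R. Russo, On the existence of vanishing at infinity symmetric solutions to the plane stationary exterior Navier–Stokes problem, *Math. Ann.* 352 (2012).

[Sa] L. I. Sazonov, On the asymptotic behavior of the solution of the two-dimensional stationary problem of the flow past a body far from it, *Math. Notes* 65 (1999).

[Sm] D. R. Smith, Estimates at infinity for stationary solutions of the Navier–Stokes equations in two dimensions, *Arch. Ration. Mech. Anal.* 20 (1965).

[Y] M. Yamazaki, The stationary Navier–Stokes equation on the whole plane with external force with antisymmetry, *Ann. Univ. Ferrara* 55 (2009).
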